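\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand\rr{\mathbb{R}}
\newcommand\zz{\mathbb{Z}}
\newcommand\vp{\mathsf{VP}}
\newcommand\vnp{\mathsf{VNP}}
\newcommand\grid{\mathrm{Grid}}
\newcommand\cyl{\mathrm{Cyl}}
\newcommand\tr{\operatorname{tr}}
\newcommand\cT{\mathcal{T}}
\newcommand\cS{\mathcal{S}}
\newcommand\be{\mathbf{e}}

\begin{document}
\title{Arithmetic Circuits:\\ Tight Polynomial Lower Bounds\\ and the Cost of Depth Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Superpolynomial lower bounds for general arithmetic circuits were announced
in November 2026. They are far from the matching upper bounds, so they do
not tell us whether any known algorithm is optimal.

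In this paper we prove lower bounds for general circuits that match
classical algorithms. Weighted counting in the intersection of $m$ automata
with $n$ states requires size $n^{m-\epsilon}$, and the product construction
achieves $O(n^m)$. Contracting a long grid network of width $k$ and bond
dimension $q$ requires size $q^{k-\epsilon}$, and the transfer matrix method
achieves $O(q^{k+3})$. The same method gives two further results:
\begin{itemize}
\item[-] The determinant of an $n\times n$ matrix with at most three nonzero
entries in each row and column can require $n^{1.63}$ operations.
\item[-] Depth reduction has a polynomial cost: some circuits of size $s$
must grow to size $s^{1.63}$ in order to reach the depth guaranteed by
Valiant, Skyum, Berkowitz and Rackoff.
\end{itemize}
These results hold over every field. Our one external tool is OpenAI's
Euclidean pricing theorem for tensors.
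\end{abstract}

\newpage
\section{Introduction}

Agrawal and Vinay~\cite{AV08} and Koiran~\cite{Koi12} studied reduction to
depth four as a route to lower bounds for general arithmetic circuits.
Superpolynomial lower bounds have now been announced by Anthropic and
OpenAI~\cite{ClaVP,OAI}, and they separate $\vp$ from $\vnp$. According to
Raz~\cite{Raz26}, the largest of these bounds is
$n^{\Omega(\log n/(\log\log n)^2)}$.

A different question arises for polynomials that do have small circuits:
are the circuits that we know the best possible? Strassen's degree
bound~\cite{Str73a,BS83} gives a positive answer for a few problems of
complexity $\Theta(n\log n)$. We are not aware of any explicit family of
polynomially bounded degree whose complexity was known to be $n^{c+o(1)}$ for
a given $c>1$. Fine-grained complexity gives many such exponents under
hypotheses on the hardness of satisfiability, but the recently announced
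$2^{o(n)}$ algorithm for 3-SAT~\cite{ClaSAT} shows the risk of relying on
them.

We obtain tight exponents with no hardness hypothesis and no restriction on
the circuits. The basic example is the contraction of a tensor network. Let
$\grid_{k,L,q}$ be the contraction of a $k\times L$ grid of tensors with bond
dimension $q$, viewed as a polynomial in the entries of these tensors. For
fixed $k$ and $L$ it has constant degree and $O(q^4)$ variables.

\begin{theorem}\label{main}
Let $k\ge1$ and $\epsilon>0$. For every sufficiently large fixed $L$, the
polynomial $\grid_{k,L,q}$ has circuits of size $O(q^{k+3})$, and for large
$q$ every circuit computing it has size at least $q^{k-\epsilon}$. This holds
over every field, even if divisions are allowed.
\end{theorem}

The ratio of the two exponents tends to 1 as $k$ grows, and this yields exact
exponents for other problems. Consider $m$ acyclic deterministic automata
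$\mathcal A_1,\ldots,\mathcal A_m$ over the alphabet $\{0,1\}$, with a
separate variable on each transition. Let $\mathcal A_i(w)$ be the product of
the variables on the run of $w$ if $w$ is accepted, and 0 otherwise. The
\emph{intersection polynomial} is $\sum_w\prod_i\mathcal A_i(w)$. If $m$ is
fixed and each automaton has at most $n$ states, this polynomial has $O(n)$
variables. The product construction of Rabin and Scott~\cite{RS59} computes it
in size $O(n^m)$. Whether that construction can be beaten is an old
question~\cite{KLV03,Weh14}, and we settle its arithmetic version.

\begin{theorem}\label{automata}
Let $m\ge2$ and $\epsilon>0$. For all large $n$ there are $m$ explicit automata
with at most $n$ states whose intersection polynomial requires circuits of size
$n^{m-\epsilon}$. This holds over every field, even if divisions are allowed.
\end{theorem}

Likewise, the homomorphism polynomial of a long grid of treewidth $m$ requires
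size $n^{m-\epsilon}$, while dynamic programming achieves $O(n^{m+1})$
(Corollary~\ref{hom}).

Our other two theorems involve the constant
$$\kappa=\sqrt{8/3}=1.6329\ldots$$
The first concerns sparse determinants, which Wiedemann's
algorithm~\cite{Wie86} computes with $O(n^2)$ operations.

\begin{theorem}\label{det}
Let $\epsilon>0$. For all large $n$ there is an explicit $n\times n$ matrix
whose entries are zeros or distinct variables, with at most three variables in
each row and column, and whose determinant requires circuits of size
$n^{\kappa-\epsilon}$. This holds over every field, even if divisions are
allowed.
\end{theorem}

The second concerns depth reduction itself. By the theorem of Valiant, Skyum,
Berkowitz and Rackoff~\cite{VSBR83}, a polynomial of degree $d\le s$ with a
circuit of size $s$ has a circuit of fan-in two, polynomial size and depth
$O(\log d\cdot\log s)$. Up to factors polynomial in $d$ and $\log s$, the new
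size is $s^3$. The same cube appears in the simpler construction
of~\cite{Koi12}, which gives a slightly larger depth. It can be replaced by the
cost of multiplying $s\times s$ matrices~\cite{MRK88}. We show that a polynomial
increase in size is unavoidable.

\begin{theorem}\label{depth}
Let $\epsilon>0$. There are arbitrarily large $d$ such that, for infinitely many
$s$, an explicit polynomial of degree $d$ has the following properties over
every field. It has a circuit of size $s$, and every circuit of fan-in two and
depth at most $d^{1/3}\log s$ computing it has size at least
$s^{\kappa-\epsilon}$.
\end{theorem}

We do not know whether $\kappa$ is the right exponent in Theorems~\ref{det}
and~\ref{depth}. Moreover, our method only sees polynomials of polylogarithmic
degree. It does not improve the largest known lower bound, and an exponential
lower bound for the permanent remains open.

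\subsection{Main Ideas and Comparison with Previous Work}

The Euclidean pricing theorem~\cite{OAI} assigns a price to every tensor whose
factors are placed at points of a Euclidean space. The price of a $q\times q$
identity matrix is $\log q$ times the distance between its two factors, and the
price of a sum of few tensors is not much larger than the largest price of a
summand. We use this theorem as a black box. Our statement of it, and our
description of the preprints~\cite{ClaVP,OAI}, follow Raz~\cite{Raz26}.

Choose a unit vector $w_e$ for each edge $e$ of a network, and place the two ends
of $e$ at $w_e$ and $-w_e$. A set $A$ of vertices then has an \emph{outflow}
$f(A)$, the signed sum of the vectors on its boundary. A circuit of size $s$
expresses the network as a sum of few tensors, each of rank at most $s$ across
some balanced cut $(A,\overline A)$. If $\|f(A)\|$ exceeds $\log_q s$, such a
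tensor is cheaper than the network. We bound its price by the wire construction
of~\cite{OAI}, as presented in Lemma~5.2 of~\cite{Raz26}. Antipodal placements
also appear in~\cite{Raz26}.

Mutually orthogonal vectors $w_e$ give an outflow equal to the square root of the
number of cut edges. This is enough for a superpolynomial bound, but on a grid of
width $k$ it only gives the exponent $\sqrt k$. Parallel vectors give outflow $k$
across a straight cut, but they cancel across other cuts. Our main idea is to
combine the two. The vectors on the $k$ rows are almost parallel, their common
direction drifts slowly along the grid, and each edge has a small private
component. A cut with very many edges has a large outflow because of the private
components. Any other balanced cut separates two long runs of columns, and the
drift prevents cancellation. Hence \emph{every} balanced cut has outflow at least
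$(1-o(1))k$.

For Theorems~\ref{det} and~\ref{depth} we also use the fact that a multiplication
gate splits the variables into three parts which share a single summation index.
Brand, Kaski and Wang~\cite{BKW26} have related three-part decompositions to
multiplicative complexity. The circuit complexity of networks is studied
in~\cite{BCK26}. Lower bounds in terms of graph width were known for monotone
circuits~\cite{KPR22}, for algorithms that are themselves tensor
networks~\cite{AKK19}, and under the exponential time hypothesis~\cite{Marx10}.

\subsection{Organization of the paper}

Section~\ref{prelim} contains the definitions, the upper bounds and the pricing
theorem. Section~\ref{products} turns circuits into sums of products, and
Section~\ref{flows} bounds the price of such sums in terms of outflows. We treat
grids in Section~\ref{grids} and cylinders in Section~\ref{cylinders}.
Theorems~\ref{automata} and~\ref{det} are proved in Section~\ref{applications},
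and Theorem~\ref{depth} in Section~\ref{polylog}.

\section{Arithmetic Circuits, Networks and Prices}\label{prelim}

A circuit over a field $K$ has inputs labeled by variables or constants, addition
gates computing $\lambda h+\lambda'h'$ with $\lambda,\lambda'\in K$, and
multiplication gates computing $hh'$. Its size is the number of arithmetic gates,
and its depth is the length of a longest path. Divisions are allowed only where
we say so. A circuit over $K$ is also a circuit over any extension of $K$, so in
all lower bound proofs we assume that $K$ is infinite. Logarithms are in base 2
unless another base is shown.

Let $G=(V,E)$ be a connected graph with $d\ge2$ vertices and maximum degree at
most 4, so that $|E|\le2d$. Let $E(v)$ be the set of edges at $v$. For an integer
$q\ge2$, the vertex $v$ owns a \emph{block} of variables $x_{v,a}$, where
$a\in[q]^{E(v)}$. The \emph{network polynomial} is
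$$P_{G,q}=\sum_{a\in[q]^E}\ \prod_{v\in V}x_{v,\,a|E(v)}.$$
It has degree $d$ and at most $dq^4$ variables.

The $k\times L$ grid has vertex set $[k]\times[L]$. Its \emph{horizontal} edges
join $(i,t)$ to $(i,t+1)$, and its \emph{vertical} edges join $(i,t)$ to
$(i+1,t)$. Column $t$ is the set $[k]\times\{t\}$. For $L\ge3$, the cylinder has in
addition horizontal edges from $(i,L)$ to $(i,1)$. We denote the two network
polynomials by $\grid_{k,L,q}$ and $\cyl_{k,L,q}$.

\begin{proposition}\label{transfer}
Let $d=kL$. We can write $\grid_{k,L,q}=M_1\cdots M_d$, where each matrix $M_j$ has
at most $q^{k+1}$ rows and columns, and has at most $q^{k+3}$ nonzero entries, all
of them variables. Likewise $\cyl_{k,L,q}=\tr(M_1\cdots M_d)$ for matrices with
the same properties. In particular, $\grid_{k,L,q}$ has a circuit of size at most
$2dq^{k+3}$.
\end{proposition}
\begin{proof}
List the vertices of the grid as $v_1,\ldots,v_d$, column by column and from top to
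bottom. Let $E_j$ be the set of edges between $\{v_1,\ldots,v_j\}$ and the other
vertices. It contains at most one horizontal edge in each row and at most one
vertical edge. Also $E_j\setminus E_{j-1}$ has at most two edges, and $E(v_j)$ is
the symmetric difference of $E_{j-1}$ and $E_j$.

Index the rows of $M_j$ by the labelings of $E_{j-1}$ and its columns by those of
$E_j$. An entry is 0 if the two labelings disagree on a common edge. Otherwise it is
$x_{v_j,a}$, where $a$ is the induced labeling of $E(v_j)$. The product of these
matrices is the network polynomial. Since $M_1$ is a row vector, multiplying from
left to right gives the size bound.

For the cylinder, cut each of the $k$ additional edges into an edge coming from an
imaginary column 0 and an edge going to an imaginary column $L+1$. The same
construction applies, and the trace identifies the labels of the two halves.
\end{proof}

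A polynomial is \emph{set-multilinear on} $A\subseteq V$ if each of its monomials is
a product of exactly one variable from each block of $A$. For a polynomial or power
series $F$, let $[F]$ denote its part that is set-multilinear on $V$. Our size
lower bounds apply to the following measure.

\begin{definition}
Let $P$ be set-multilinear on $V$. We denote by $\mu(P)$ the least $s\ge1$ such that
$P$ is in the Zariski closure of the set of all $[F]$, where $F$ has a circuit with
at most $s$ multiplication gates.
\end{definition}

The next lemma is a form of Strassen's elimination of divisions~\cite{Str73b}.

\begin{lemma}\label{division}
Suppose that a polynomial $F(y)$ has a circuit with divisions of size $s\ge1$. Let
$a$ be a point and $\Lambda$ a linear map. Then $\mu([F(a+\Lambda x)])\le ds$.
\end{lemma}
\begin{proof}
For all $a'$ in a nonempty Zariski open set, every gate is defined at $a'$ and no
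divisor vanishes there. After the substitution $y=a'+\Lambda x$, each gate computes a
power series, and each divisor has the form $c(1-g)$ with $c\neq0$ and $g(0)=0$. Modulo
terms of degree greater than $d$, dividing by it amounts to multiplying by
$c^{-1}(1+g+\cdots+g^d)$. This takes $d$ multiplications in all, by Horner's rule.
Hence $\mu([F(a'+\Lambda x)])\le ds$. This is a closed condition on $a'$, because the
coefficients of $[F(a'+\Lambda x)]$ are polynomials in $a'$. It holds on a dense set, so
it holds at $a$.
\end{proof}

We now turn to prices. For a finite nonempty set $S\subseteq\rr^D$, let
$$\delta(S)=\sqrt{2\pi}\;\mathbb E\max_{y\in S}\langle g,y\rangle,$$
where $g$ is a standard Gaussian vector. We have $\delta(\eta S)=\eta\delta(S)$ for
$\eta>0$, and $\delta(\{y,y'\})=\|y-y'\|$. The range of three real numbers is half the
sum of their pairwise distances, so for three points $\delta$ is half the perimeter of
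their triangle. Finally, if $S$ consists of at most $r$ points of the unit ball, the
standard bound $\sqrt{2\ln r}$ on the expected maximum gives
\begin{equation}\label{gauss}
\delta(S)\le3\sqrt{\log r}.
\end{equation}

A \emph{placed tensor} is a tensor over $K$ together with a point of $\rr^D$, called a
\emph{site}, for each of its factors. Factors with the same site are regarded as a single
factor, namely their tensor product. One-dimensional factors may be inserted or deleted.

\begin{theorem}[Euclidean pricing~\cite{OAI}; Theorems 1 and 2 in~\cite{Raz26}]\label{pricing}
For every field $K$ and every $D\ge1$ there is a function $H$ from placed tensors to
$\rr\cup\{-\infty\}$ with the following properties. In (iii) and (iv), $S$ is the set of
occupied sites.
\begin{itemize}
\item[(i)] $H(T\otimes U)=H(T)+H(U)$, where the factors of $T$ and $U$ keep their sites.
\item[(ii)] Applying a linear map at each site does not increase $H$.
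\item[(iii)] $H\left(\sum_{l=1}^s\be_l\otimes\cdots\otimes\be_l\right)=\delta(S)\log s$.
\item[(iv)] If $T_1,\ldots,T_M$ have the same format and placement, then
$H(T_1+\cdots+T_M)\le\max_jH(T_j)+\delta(S)\log M$.
\item[(v)] For a fixed format and placement and for $c\in\rr$, the set
$\{T:H(T)\le c\}$ is Zariski closed.
\end{itemize}
\end{theorem}

We call the tensor $\sum_{a=1}^q\be_a\otimes\be_a$ a \emph{wire}. By (iii), a wire between
$y$ and $y'$ has price $\|y-y'\|\log q$.

\section{From Circuits to Sums of Products}\label{products}

Let $(A_1,\ldots,A_r)$ be a partition of $V$, possibly with empty parts. We say that $T$
has \emph{rank at most $s$ across} this partition if
$$T=\sum_{l=1}^s\prod_{i=1}^rg_{l,i},$$
where $g_{l,i}$ is set-multilinear on $A_i$. Merging two parts preserves this property.

A \emph{tree on} a nonempty set $A$ is a rooted tree whose leaves are labeled bijectively
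by $A$ and whose internal nodes have a left and a right child. There are
$(2d-2)!/(d-1)!\le(2d)^d$ trees on $V$. Such a tree defines two kinds of partitions.
\begin{itemize}
\item[-] An internal node defines three parts: the leaves below its left child, the leaves
below its right child, and all the other leaves.
\item[-] A leaf $v$ at depth $j$ defines $j+1$ nonempty parts: $\{v\}$, and the leaf sets
of the $j$ subtrees hanging off the path from the root to $v$.
\end{itemize}
The following proposition sorts the parse trees of a circuit by their shape, a familiar
device (see for instance~\cite{LLS19}).

\begin{proposition}\label{shapes}
Suppose that $F$ has a circuit of depth $\Delta$ with at most $s$ multiplication gates.
Then $[F]=\sum_{\cT}F_{\cT}$, where $\cT$ ranges over the trees on $V$, and:
\begin{itemize}
\item[(i)] $F_\cT$ has rank at most $s$ across the partition defined by any internal node
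of $\cT$;
\item[(ii)] $F_\cT$ has rank at most $3^\Delta$ across the partition defined by any leaf
of $\cT$.
\end{itemize}
\end{proposition}
\begin{proof}
For each gate $g$ and each tree $\cT$ on a set $A\subseteq V$ we define a polynomial $g_\cT$,
set-multilinear on $A$. For an input gate, $g_\cT=g$ if $\cT$ is a single leaf $v$ and $g$ is
a variable of the block of $v$; otherwise $g_\cT=0$. For $g=\lambda h+\lambda'h'$, put
$g_\cT=\lambda h_\cT+\lambda'h'_\cT$. For $g=hh'$, put
\begin{equation}\label{rule}
g_\cT=h'(0)\,h_\cT+h(0)\,h'_\cT+h_{\cT_1}h'_{\cT_2}.
\end{equation}
Here $\cT_1$ and $\cT_2$ are the left and right subtrees of the root, and the last term is
absent if $\cT$ is a leaf. By induction on $g$, the sum of the $g_\cT$ over all trees on $A$
is the part of $g$ that is set-multilinear on $A$. The output gate gives the decomposition
of $[F]$.

For (i), fix a tree $\cS$ with left and right subtrees $\cS_1$ and $\cS_2$. We claim that if
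$\cS$ is the subtree below a node of $\cT$, then for every gate $g$
$$g_\cT=\sum_{hh'}c_{hh'}\,h_{\cS_1}h'_{\cS_2}.$$
The sum is over the multiplication gates of the circuit, and $c_{hh'}$ is set-multilinear on
the leaves of $\cT$ outside $\cS$. We use induction on $g$, for all such $\cT$ at once. Inputs
give 0, and the claim is preserved by linear combinations. It remains to consider the last
term of~(\ref{rule}). If $\cT=\cS$, it has the required form. Otherwise $\cS$ lies in $\cT_1$
or in $\cT_2$. We then apply the induction hypothesis to the corresponding factor and absorb
the other factor into the coefficients.

For (ii), fix $v$. We claim that for a gate $g$ of depth $j$ and a tree $\cT$ containing $v$,
the rank of $g_\cT$ across the partition of the leaves of $\cT$ defined by $v$ is at most
$3^j$. This is clear for inputs, and additions follow by induction. In the last term
of~(\ref{rule}), one factor contains $v$ and has rank at most $3^{j-1}$, and the other is
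supported on a single part. Each of the first two terms also has rank at most $3^{j-1}$.
\end{proof}

\section{From Sums of Products to Flows}\label{flows}

A \emph{flow} on $G$ consists of an orientation and a unit vector $w_e\in\rr^D$ for each
edge $e$. No conservation law is required. A \emph{port} is a pair $(v,e)$ with $e\in E(v)$.
Its site $y_{v,e}$ is $w_e$ if $v$ is the tail of $e$, and $-w_e$ if $v$ is the head. The
\emph{outflow} of $A\subseteq V$ is
$$f(A)=\sum_{v\in A}\ \sum_{e\in E(v)}y_{v,e}.$$
Edges inside $A$ contribute nothing, and the outflows of the parts of a partition sum to 0.

The coefficients of a set-multilinear polynomial on $V$ form a tensor with one factor $K^q$
for each port. We place these factors at the sites $y_{v,e}$, so that every such polynomial
has a price. The tensor of $P_{G,q}$ is a product of $|E|$ wires of length 2. Therefore
\begin{equation}\label{priceP}
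H(P_{G,q})=2|E|\log q.
\end{equation}

\begin{definition}
Let $\gamma>0$. A set-multilinear polynomial on $V$ has \emph{slack} $\gamma$ if it has rank
at most $s$ across a partition $(A_1,\ldots,A_r)$, for some $s\ge1$, and there are points
$u_1,\ldots,u_r$ in the unit ball such that
$$\sum_{i=1}^r\langle f(A_i),u_i\rangle-\delta(\{u_1,\ldots,u_r\})\log_qs\ \ge\ \gamma.$$
\end{definition}

\begin{lemma}\label{cheap}
If $T$ has slack $\gamma$, then
$H(T)\le\left(2|E|-\frac{\gamma^2}{4|E|}\right)\log q$.
\end{lemma}
\begin{proof}
Write $T=\sum_{l=1}^s\prod_ig_{l,i}$, and let $\eta=\gamma/(2|E|)$. Let $W$ be the tensor
product of the following placed tensors:
\begin{itemize}
\item[-] $\sum_{l=1}^s\be_l^{\otimes r}$, with its $i$-th factor at $\eta u_i$;
\item[-] for each port $(v,e)$, a wire between $y_{v,e}$ and $\eta u_i$, where $v\in A_i$.
\end{itemize}
For each $i$, the site $\eta u_i$ holds a copy of the index $l$ and one label for each port
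of $A_i$. These labels specify a monomial. Apply the linear form which sends this basis vector
to the coefficient of that monomial in $g_{l,i}$, and leave the ends at the ports unchanged.
Where sites coincide, take the tensor product of these maps. The result is $T$, so
$H(T)\le H(W)$.

For a unit vector $y$ and $\|u\|\le1$, the inequality $\sqrt{1+z}\le1+z/2$ gives
$\|y-\eta u\|\le1-\eta\langle y,u\rangle+\eta^2/2$. Summing over the $2|E|$ ports, we get
\begin{align*}
\frac{H(W)}{\log q}
&\le2|E|+|E|\eta^2-\eta\sum_i\langle f(A_i),u_i\rangle
 +\eta\,\delta(\{u_1,\ldots,u_r\})\log_qs\\
&\le2|E|+|E|\eta^2-\eta\gamma\ =\ 2|E|-\frac{\gamma^2}{4|E|}.\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{criterion}
Let $p\ge1$ and suppose that $\log q\ge50p^2d^3$. For any flow, $P_{G,q}$ is not in the
Zariski closure of the set of sums of at most $(2d)^d$ polynomials with slack $1/p$.
\end{proposition}
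\begin{proof}
There are at most $4d$ sites, all in the unit ball. By Lemma~\ref{cheap},
Theorem~\ref{pricing}(iv) and~(\ref{gauss}), any such sum has price at most
$$2|E|\log q-\frac{\log q}{8dp^2}+3\sqrt{\log(4d)}\cdot d\log(2d).$$
Since $\sqrt{\log(4d)}\,\log(2d)\le2d$ for $d\ge2$, the last term is at most $6d^2$. The
subtracted term is at least $6.25\,d^2$. By Theorem~\ref{pricing}(v), every point of the
closure therefore has price at most $2|E|\log q-d^2/4$. This is less than~(\ref{priceP}).
\end{proof}

To apply this proposition we will estimate a single quantity. For a partition
$(A_1,\ldots,A_r)$, let
$$\Phi=\Big(\sum_{i=1}^r\|f(A_i)\|^2\Big)^{1/2}.$$

\begin{lemma}\label{twothree}
Suppose that $T$ has rank at most $s$ across a partition into $r$ parts. Then $T$ has slack
$\gamma$ in each of the following cases:
\begin{itemize}
\item[(i)] $r=2$ and $\Phi/\sqrt2\ge\log_qs+\gamma$;
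\item[(ii)] $r=3$ and $\Phi\ge\frac32\log_qs+\gamma$.
\end{itemize}
\end{lemma}
\begin{proof}
In case (i) we have $f(A_2)=-f(A_1)$, so $\|f(A_1)\|=\Phi/\sqrt2$. Take
$u_1=f(A_1)/\|f(A_1)\|$ and $u_2=0$, for which $\delta=1$.

In case (ii) take $u_i=f(A_i)/\Phi$, so that $\sum_i\langle f(A_i),u_i\rangle=\Phi$. From
$\sum_iu_i=0$ and $\sum_i\|u_i\|^2=1$ we get $\sum_{i<j}\|u_i-u_j\|^2=3$. By the
Cauchy--Schwarz inequality the perimeter is at most 3, and hence $\delta\le3/2$.
\end{proof}

\section{Lower Bound for Grids}\label{grids}

From now on $G$ is the $k\times L$ grid or cylinder, and $d=kL$. We fix an integer $p\ge4$,
which controls the precision, and set
$$b=3pk^2,\qquad\ell=pb,\qquad B=2kb\ell=18p^3k^5.$$
Our flows are built from unit vectors $z_t$, to be specified below, and from orthonormal
vectors $\xi_e$ ($e\in E$) which are orthogonal to all the $z_t$. A horizontal edge between
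columns $t$ and $t+1$ is oriented from $t$ to $t+1$ and carries
$$w_e=\sqrt{1-1/p}\;z_t+\sqrt{1/p}\;\xi_e.$$
A vertical edge is oriented arbitrarily and carries $w_e=\xi_e$.

Let $n_t(A)$ be the number of vertices of $A$ in column $t$, and let
$$Z(A)=\sum_t\big(n_t(A)-n_{t+1}(A)\big)z_t.$$
Here $t$ ranges over $[L-1]$ for the grid and over $\zz/L\zz$ for the cylinder. We think of a
partition as a coloring, and call an edge \emph{cut} if its ends have different colors. A cut
edge $e$ gives a component of length at least $1/\sqrt p$ along $\xi_e$ to two of the
outflows. Therefore
\begin{equation}\label{energy}
\Phi^2\ \ge\ \frac2p\cdot\#\{\mbox{cut edges}\}+\Big(1-\frac1p\Big)\sum_i\|Z(A_i)\|^2.
\end{equation}
In particular, $\Phi^2\ge6k^2$ as soon as at least $b$ edges are cut.

To deal with the other partitions, we divide the columns into $\ell$ \emph{classes} according
to their residue modulo $\ell$. A class is \emph{clean} if each of its columns is
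monochromatic.

\begin{lemma}\label{clean}
Consider a partition of the grid or the cylinder with fewer than $b$ cut edges. At least
$(1-1/p)\ell$ classes are clean, and every part with at least $B$ vertices contains a whole
column from every class.
\end{lemma}
\begin{proof}
A column that is not monochromatic contains a cut edge. Hence fewer than $b=\ell/p$ classes
are not clean.

Now delete the columns that contain an end of a cut edge. Fewer than $2b$ columns are deleted.
The remaining ones form at most $2b$ intervals of $[L]$, and each interval is monochromatic.
A part all of whose intervals have fewer than $\ell$ columns has fewer than
$k(2b+2b(\ell-1))=B$ vertices. Thus a part with at least $B$ vertices contains $\ell$
consecutive columns.
\end{proof}

On the grid we let $z_t$ be a sliding window:
\begin{equation}\label{window}
z_t=\frac1{\sqrt\ell}\,(\alpha_t+\alpha_{t+1}+\cdots+\alpha_{t+\ell-1}),
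\end{equation}
where the $\alpha_j$ are orthonormal. Extend $n_t=n_t(A)$ to all integers by setting $n_t=n_1$
for $t<1$ and $n_t=n_L$ for $t>L$. The coefficient of $\alpha_j$ in $Z(A)$ telescopes to
$(n_{j-\ell+1}-n_{j+1})/\sqrt\ell$. Hence
\begin{equation}\label{telescope}
\|Z(A)\|^2=\frac1\ell\sum_{t\in\zz}\big(n_t(A)-n_{t+\ell}(A)\big)^2.
\end{equation}
The right-hand side is a sum of squares, so distant pieces of the boundary of $A$ cannot
cancel.

\begin{lemma}\label{gridflow}
For this flow on the grid:
\begin{itemize}
\item[(i)] If $(A_1,A_2)$ is a partition with $|A_1|,|A_2|\ge B$, then
$\Phi\ge\sqrt2\,(1-1/p)k$.
\item[(ii)] If $(A_1,A_2,A_3)$ is a partition with $|A_1|,|A_2|\ge B$, and $A_3$ contains the
first and last columns, then $\Phi\ge\sqrt6\,(1-1/p)k$.
\end{itemize}
\end{lemma}
\begin{proof}
By~(\ref{energy}) we may assume that fewer than $b$ edges are cut. List in order the colors of
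the columns of a clean class. By~(\ref{telescope}), each change of color in this list
contributes $2k^2/\ell$ to $\sum_i\|Z(A_i)\|^2$. By Lemma~\ref{clean}, colors 1 and 2 both occur
in the list, so there is at least one change.

In case (ii), the extension of $n_t$ continues the list with color 3 in both directions. It then
has at least three changes.

If each clean class has at least $c$ changes, Lemma~\ref{clean} and~(\ref{energy}) give
$\Phi^2\ge2c(1-1/p)^2k^2$. Take $c=1$ and $c=3$.
\end{proof}

We can now prove our main lower bound.

\begin{theorem}\label{gridbound}
If $L\ge54p^3k^4$ and $\log q\ge50p^2(kL)^3$, then
$$\mu(\grid_{k,L,q})>q^{(1-2/p)k}.$$
\end{theorem}
\begin{proof}
Let $1\le s\le q^{(1-2/p)k}$, and let $F$ have a circuit with at most $s$ multiplication gates.
Write $[F]=\sum_\cT F_\cT$ as in Proposition~\ref{shapes}. In a tree $\cT$, start from the root
and move to the child with more leaves until at most $2d/3$ leaves remain. The set $A$ of these
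leaves and its complement both have at least $d/3\ge B$ elements.

By Proposition~\ref{shapes}(i), applied to the parent of the node reached, $F_\cT$ has rank at
most $s$ across $(A,V\setminus A)$. By Lemma~\ref{gridflow}(i),
$$\Phi/\sqrt2\ge(1-1/p)k\ge\log_qs+1/p.$$
Thus every $F_\cT$ has slack $1/p$, by Lemma~\ref{twothree}(i). By
Proposition~\ref{criterion}, $\grid_{k,L,q}$ is not in the closure of the set of these
polynomials $[F]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The upper bound is Proposition~\ref{transfer}. For the lower bound take
$p\ge\max(4,4k/\epsilon)$. By Theorem~\ref{gridbound} and Lemma~\ref{division}, a circuit with
divisions has size at least $q^{k-\epsilon/2}/d$. This exceeds $q^{k-\epsilon}$ for large $q$.
\end{proof}

The width need not be constant. Take $p=k$ and $L=54k^7$. For large $q$ and
$4\le k\le(\log q)^{1/27}$, the hypotheses of Theorem~\ref{gridbound} hold, and the circuit
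complexity of $\grid_{k,L,q}$ lies between $q^{k-2}$ and $q^{k+4}$. In particular, every rational
exponent is attained by an explicit family.

\begin{corollary}
For every rational $c\ge1$ there is an explicit family of polynomials in $\Theta(n)$ variables
whose circuit complexity is $n^{c+o(1)}$ over every field.
\end{corollary}
\begin{proof}
Take $k=\lceil\log\log n\rceil$, $L=54k^7$ and $q=\lfloor n^{c/k}\rfloor$, and add the sum of $n$
new variables to $\grid_{k,L,q}$.
\end{proof}

\section{Lower Bound for Cylinders}\label{cylinders}

An arc of the cylinder has two ends. With the flow~(\ref{window}) their contributions are
orthogonal, which leads to the exponent $\sqrt2\,k$. We do better by giving opposite columns
partly opposite directions.

Let $L=N\ell$, where $N$ is even and $N\ge36\ell$. Note that $b/N\le1/(36p)\le1/144$. Take
orthonormal vectors $\alpha_j,\beta_j$ ($j\in\zz/L\zz$), and set
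$$z_t=\sqrt{\frac2{3\ell}}\;\sum_{j=t}^{t+\ell-1}\alpha_j
+\sqrt{\frac1{3L}}\,\Bigg(\sum_{j=t}^{t+L/2-1}\beta_j-\sum_{j=t+L/2}^{t+L-1}\beta_j\Bigg).$$
These are unit vectors. Telescoping as before, we obtain
\begin{equation}\label{telescope2}
\|Z(A)\|^2=\frac2{3\ell}\sum_{t\in\zz/L\zz}(n_t-n_{t+\ell})^2
+\frac4{3L}\sum_{t\in\zz/L\zz}(n_t-n_{t+L/2})^2.
\end{equation}

\begin{lemma}\label{cylflow}
Consider a partition of the cylinder into $r$ parts, each with at least $B$ and at most $d/2+B$
vertices. If $r=2$, then $\Phi/\sqrt2\ge\kappa(1-2/p)k$. If $r=3$, then
$\Phi\ge\sqrt6\,(1-1/p)k$.
\end{lemma}
\begin{proof}
Both bounds follow from $\Phi^2\ge6k^2$, so we may assume that fewer than $b$ edges are cut. A clean
class gives a cyclic list of $N$ colors, in which all $r$ colors occur by Lemma~\ref{clean}. Let $c$
be the number of maximal monochromatic arcs of this list, which is also its number of changes of
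color. Let $\varphi$ be the fraction of positions whose color differs from that of the opposite
position. By~(\ref{telescope2}), the class contributes $\sigma k^2/\ell$ to $\sum_i\|Z(A_i)\|^2$,
where
$$\sigma=\frac43\,c+\frac83\,\varphi.$$

We first bound the number of positions of one color $i$. The columns contained in $A_i$ form fewer
than $b$ maximal runs, since each run is followed by a cut edge. A run of $j$ columns meets the class
at most $j/\ell+1$ times. Color $i$ therefore occupies at most
$$\frac{|A_i|}{k\ell}+b\le\frac N2+3b$$
positions. If these positions form a single arc, all but at most $6b$ of them are opposite to another
color.

Suppose that $r=2$. If $c\ge4$, then $\sigma\ge16/3$. Otherwise $c=2$ and $\varphi\ge1-12b/N$. In both
cases $\sigma\ge\frac{16}3(1-1/p)$. Summing over the clean classes in~(\ref{energy}) gives
$\Phi^2\ge\frac{16}3(1-1/p)^3k^2$. The claim follows since $(1-1/p)^{3/2}\ge1-2/p$.

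Suppose that $r=3$. We check that $\sigma\ge6$. This is clear if $c\ge5$. If $c=4$, two of the colors
form single arcs, and together they occupy at least $N/2-3b$ positions. Hence
$\varphi\ge1/2-15b/N\ge1/4$, which suffices. If $c=3$, then $\varphi\ge1-18b/N\ge3/4$, which also
suffices. Summing over the clean classes gives $\Phi^2\ge6(1-1/p)^2k^2$.
\end{proof}

\begin{theorem}\label{cylbound}
Let $L=N\ell$, with $N$ even and $N\ge36\ell$. If $\log q\ge50p^2(kL)^3$, then
$$\mu(\cyl_{k,L,q})>q^{\kappa(1-3/p)k}.$$
\end{theorem}
\begin{proof}
Let $1\le s\le q^{\kappa(1-3/p)k}$. As in Theorem~\ref{gridbound}, it is enough to show that each
$F_\cT$ has slack $1/p$ when $F$ has a circuit with at most $s$ multiplication gates. Take a lowest node
of $\cT$ with more than $d/2$ leaves below it. It defines three parts with at most $d/2$ vertices each,
across which $F_\cT$ has rank at most $s$.

If all three parts have at least $B$ vertices, apply Lemmas~\ref{cylflow} and~\ref{twothree}(ii), noting
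that $\frac32\kappa=\sqrt6$. Otherwise, merge a part with fewer than $B$ vertices into another part. The
two remaining parts have at most $d/2+B$ vertices each, and hence at least $d/2-B\ge B$. Now apply
Lemmas~\ref{cylflow} and~\ref{twothree}(i).
\end{proof}

\section{Application to Automata, Homomorphisms and Determinants}\label{applications}

In this section $k$, $p$ and $L$ are constants and $q$ tends to infinity. We always choose $L$ so that
Theorem~\ref{gridbound} or Theorem~\ref{cylbound} applies. For the first two applications we set $k=mh$
and divide the rows of the grid into $m$ \emph{bands} of $h$ consecutive rows.

\begin{proof}[Proof of Theorem~\ref{automata}]
Let $q$ be a power of 2, and keep the notation $v_j,E_j$ of Proposition~\ref{transfer}. We encode a
labeling $a\in[q]^E$ as a binary word with $d$ phases. Phase $j$ lists the labels of the edges in
$E_j\setminus E_{j-1}$ and ends with an extra letter 0. Each automaton accepts exactly these words.

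The state of $\mathcal A_i$ records the position in the word. During phase $j$ it also records the bits read
so far of the labels of those edges of $E_{j-1}\cup E_j$ that meet band $i$. There are at most $h+1$
horizontal and 2 vertical edges of this kind. Hence $\mathcal A_i$ is deterministic and acyclic, and it has
$O(q^{h+3}\log q)$ states.

If $v_j$ is in band $i$, the state of $\mathcal A_i$ before the last letter of phase $j$ determines
$a|E(v_j)$. Substitute $x_{v_j,a|E(v_j)}$ for the variable of the transition on this letter, and 1 for all
the other variables. The intersection polynomial becomes $\grid_{mh,L,q}$. By Lemma~\ref{division} and
Theorem~\ref{gridbound}, it requires size $q^{(1-2/p)mh}/d$.

Given $n$, take the largest $q$ for which the automata have at most $n$ states. Then
$q^{h+3}\ge n^{1-o(1)}$, and the lower bound exceeds $n^{m-\epsilon}$ if $h$ and $p$ are large enough.
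\end{proof}

The (colored) homomorphism polynomial of a graph $\Gamma$ is
$$\mathrm{Hom}_{\Gamma,n}=\sum_{\phi:V(\Gamma)\to[n]}\ \prod_{uv\in E(\Gamma)}y_{uv,\phi(u),\phi(v)}.$$
If $\Gamma$ is fixed and has treewidth $m$, dynamic programming computes it in size $O(n^{m+1})$.

\begin{corollary}\label{hom}
Let $m\ge3$ and $\epsilon>0$. If $\Gamma$ is a sufficiently long grid with $m$ rows, then
$\mathrm{Hom}_{\Gamma,n}$ requires circuits of size $n^{m-\epsilon}$ for all large $n$.
\end{corollary}
\begin{proof}
Let $\Gamma$ have $L+1$ columns, and let $q=\lfloor n^{1/(h+2)}\rfloor$. In the $mh\times L$ grid, let
\emph{cell} $(i,t)$ be the intersection of band $i$ with column $t$. At most $h+2$ edges leave this cell to
the left, upward or downward. Let $\phi(i,t)$ encode a labeling of these edges, and let $\phi(i,L+1)$ encode
the empty labeling. Set to 0 all variables that involve an unused value of $\phi$.

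On a vertical edge of $\Gamma$, substitute 1 if the two labelings are consistent and 0 otherwise. On the edge
from $(i,t)$ to $(i,t+1)$, the two labelings determine the labels of all the edges leaving cell $(i,t)$.
Substitute the product of the $h$ variables of this cell, summed over the labels of its inner edges. Each such
sum is computed along the cell with $O(q^2)$ operations.

These substitutions cost $O(n^2q^2)$ gates and produce $\grid_{mh,L,q}$. Hence $\mathrm{Hom}_{\Gamma,n}$
requires size $q^{(1-2/p)mh}-O(n^2q^2)$. Take $h$ and $p$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{det}]
Write $\cyl_{k,L,q}=\tr(M)$ with $M=M_1\cdots M_d$, as in Proposition~\ref{transfer}. Form a weighted directed
graph with layers indexed by $\zz/d\zz$, in which $M_j$ gives the edges from layer $j-1$ to layer $j$. At each
vertex, route the incoming edges through a binary tree, and do the same for the outgoing edges. The new edges
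have weight 1. All in-degrees and out-degrees are now at most 2, and there are $O(q^{k+3})$ vertices. Choose
$q=\Theta(n^{1/(k+3)})$ so that there are at most $n$ vertices, and add isolated vertices to reach exactly $n$.

Let $W$ be the weighted adjacency matrix. Then $I-W$ has at most three nonzero entries in each row and column.
The matrix of the theorem has distinct variables in these positions.

The vertices outside layer 0 induce an acyclic graph, so their block of $I-W$ has determinant 1. The Schur
complement of this block is $I-M$. Therefore
$$\det(I-W)=\det(I-M)=1-\tr(M)+(\mbox{terms of degree at least }2d),$$
and $[\det(I-W)]=-\cyl_{k,L,q}$. The sign does not affect $\mu$. By Lemma~\ref{division} and
Theorem~\ref{cylbound}, the determinant requires size $q^{\kappa(1-3/p)k}/d$. This exceeds
$n^{\kappa-\epsilon}$ if $k$ and $p$ are large enough.
\end{proof}

Baur and Strassen~\cite{BS83} showed that the gradient of a polynomial is at most a constant factor harder to
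compute than the polynomial itself. Nothing similar holds for the Laplacian.

\begin{corollary}
Let $\epsilon>0$ and suppose that the characteristic is not 2. There is an explicit family of polynomials $F$ of
constant degree, with circuits of size $s\to\infty$, such that $\sum_i\partial^2F/\partial x_i^2$ requires size
$s^{\kappa-\epsilon}$.
\end{corollary}
\begin{proof}
Let $F=y^{\mathsf T}My$, with $M$ as above and $y$ a vector of new variables. It has a circuit of size
$O(q^{k+3})$. It is multilinear in the old variables, so its Laplacian is $2\tr(M)=2\,\cyl_{k,L,q}$. Apply
Theorem~\ref{cylbound} with $k$ and $p$ large.
\end{proof}

\section{The Cost of Reduction to Polylogarithmic Depth}\label{polylog}

The circuit of Proposition~\ref{transfer} multiplies a vector by one matrix at a time. A shallow circuit cannot
proceed in this way. Its parse trees must combine two large sets of vertices that avoid both ends of the grid, and
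Lemma~\ref{gridflow}(ii) shows that this is expensive.

\begin{proposition}\label{shallow}
Let $r\ge2$, $L=3r^2B$ and $\log q\ge50p^2(kL)^3$. Every circuit for $\grid_{k,L,q}$ of depth
$$\Delta\le\frac{r\log q}{10\sqrt{p\log r}}$$
has more than $q^{\kappa(1-2/p)k}$ multiplication gates.
\end{proposition}
\begin{proof}
Suppose that such a circuit has at most $s$ multiplication gates, where $1\le s\le q^{\kappa(1-2/p)k}$. We use the
flow of Section~\ref{grids} and the decomposition of Proposition~\ref{shapes}. We show that each $F_\cT$ has slack
$1/p$, which contradicts Proposition~\ref{criterion}.

Assume first that $\cT$ has a leaf at depth at least $r$. By Proposition~\ref{shapes}(ii), after merging some parts,
$F_\cT$ has rank at most $3^\Delta$ across a partition into exactly $r$ nonempty parts. The grid is connected, so each
part $A_i$ has an edge $e$ on its boundary. For the right choice of sign, $u_i=\pm\xi_e$ satisfies
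$\langle f(A_i),u_i\rangle\ge1/\sqrt p$. By~(\ref{gauss}) and the inequality $3\log3<5$,
$$\sum_i\langle f(A_i),u_i\rangle-\delta(\{u_1,\ldots,u_r\})\log_q3^\Delta
\ \ge\ \frac r{\sqrt p}-\frac{5\Delta\sqrt{\log r}}{\log q}\ \ge\ \frac r{2\sqrt p}\ \ge\ \frac1p.$$

Assume now that all leaves have depth less than $r$. Remove from $\cT$ the paths from the root to the $2k$ leaves of
the first and last columns. At most $2kr$ subtrees remain, and they contain $d-2k\ge2kr^2B$ leaves. One of them
therefore has at least $rB$ leaves. Walk down from its root, always to the child with more leaves. The walk has fewer
than $r$ steps. If the other child had fewer than $B$ leaves at each step, the subtree would have at most
$1+(r-1)(B-1)<rB$ leaves. Hence some node of this subtree has at least $B$ leaves below each of its children.

The partition defined by this node satisfies the hypotheses of Lemma~\ref{gridflow}(ii). Thus
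$$\Phi\ge\sqrt6\,(1-1/p)k\ge\tfrac32\log_qs+1/p.$$
By Proposition~\ref{shapes}(i) and Lemma~\ref{twothree}(ii), $F_\cT$ has slack $1/p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{depth}]
We may assume that $\epsilon<1$. Fix $k$ and $p$ such that $\kappa(1-2/p)k\ge(\kappa-\epsilon)(k+4)$. Let $L=3r^2B$, so
that $d=3kBr^2$, and take any $q$ with $\log q\ge50p^2d^3$. By Proposition~\ref{transfer}, $\grid_{k,L,q}$ has a circuit
of size at most $s=2dq^{k+3}$, and $s\le q^{k+4}$. For all sufficiently large $r$,
$$d^{1/3}\log s\le(3kBr^2)^{1/3}(k+4)\log q\le\frac{r\log q}{10\sqrt{p\log r}}.$$
By Proposition~\ref{shallow}, a circuit of depth at most $d^{1/3}\log s$ has size at least
$q^{\kappa(1-2/p)k}\ge s^{\kappa-\epsilon}$.
\end{proof}

\end{document}
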